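\documentclass[11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}

\def\H{{\mathsf H}}
\def\M{{\mathsf M}}
\def\m{{\mathsf m}}
\def\sL{{\mathsf L}}
\def\R{{\mathbb R}}
\def\Z{{\mathbb Z}}
\def\N{{\mathbb N}}
\def\C{{\mathbb C}}
\def\B{{\mathbb B}}
\def\E{{\mathbb E}}
\def\d{{\rm d}}
\def\col{{\rm col}}
\def\row{{\rm row}}
\def\fA{{\mathfrak A}}
\def\fddto{\xrightarrow{\textit{f.d.d.}}}
\def\pp#1{\left(#1\right)}
\def\ccbb#1{\left\{#1\right\}}
\newcommand{\proba}{\mathbb P}
\newcommand{\ind}{{\bf 1}}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Conj}[Thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{Rem}[Thm]{Remark}
\numberwithin{equation}{section}

\title[Conditional limits of the KPZ fixed point and fractional Airy lines]{A continuum of conditional limits of the KPZ fixed point, and Airy lines of fractional index}
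\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}\sloppy
\begin{abstract}
We construct a one-parameter family of random fields $\H^c$, $c>0$, as limits of the KPZ fixed point conditioned on its future profile. Every member has the $1:2:3$ scaling invariance and the shear invariance of the KPZ fixed point with step initial condition, which is the member $c=1$. For every integer $k$, the curve $\H^k(\cdot,1)$ is the $k$-th line of the parabolic Airy line ensemble. The index of the Airy lines can therefore be taken real, and the line of index $c$ has upper tail $\exp(-\frac43cy^{3/2}(1+o(1)))$. We prove that $\H^c$ is the scaling limit of an explicit growth process on Young diagrams. More generally, we obtain a limit field for every bounded density of slopes that stays away from zero at infinity. When the density equals one outside a compact set, the limit is the Doob transform of the KPZ fixed point by an explicit Fredholm determinant.
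\end{abstract}
\maketitle

\section{Introduction and main results}
\subsection{The model and main results}
Let $\{\H(x,t)\}_{x\in\R,t>0}$ be the KPZ fixed point with step initial condition \cite{MQR}. Liu and Wang \cite{LW} conditioned it on a large height at a later time, and found a limit made of two independent Brownian bridges. This conditioning is now understood in considerable detail: see \cite{GHZ} for the geodesic, \cite{DDV,DT} for large deviations and limit shapes, \cite{LZ} for the field near the conditioned point, and \cite{LLY} for the edge of the affected region.

Conditioning on one height singles out a direction and a scale. Here we ask what else can be obtained by conditioning on the future, and we find a continuum of limits that single out neither. They pass through all the lines of the parabolic Airy line ensemble $\fA_1>\fA_2>\cdots$ of \cite{CH}, which we normalize so that $\fA_1$ has the law of $\H(\cdot,1)$.

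We identify a Young diagram $\mu$ with its boundary path
\[
\mu(j):=|j|+2\,\#\{(a,b)\in\mu: b-a=j\},\qquad j\in\Z,
\]
where $a$ is the row and $b$ the column of a box. The path has steps $\pm1$ and is interpolated linearly. TASEP with step initial condition is the process $\{\lambda_T\}_{T\ge0}$ that starts from $\emptyset$ and adds each addable box at rate one.

Let $\Omega(\mu;c)$ be the {\em order polynomial} of $\mu$. For $c\in\N$ it counts the fillings of $\mu$ by $1,\dots,c$ that weakly increase along rows and columns. Its coefficients are nonnegative \cite{FMP}, so it is positive for all real $c>0$. Let $\lambda^c$ be the process that starts from $\emptyset$ and jumps
\[
\mbox{from $\mu$ to $\mu+\square$ at rate }\quad \frac{\Omega(\mu+\square;c)}{\Omega(\mu;c)}.
\]
Then $\lambda^1$ is TASEP, and we shall see that every $\lambda^c$ is a Doob transform of TASEP. Set
\begin{equation}\label{eq:scaling}
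\H^c_\delta(x,t):=\delta^{-2}t-\delta\,\lambda^c_{2\delta^{-3}t}\pp{2\delta^{-2}x},\qquad\delta>0.
\end{equation}
Convergence of finite-dimensional distributions is written $\fddto$.

\begin{Thm}\label{thm:1}
For every $c>0$ there is a random field $\{\H^c(x,t)\}_{x\in\R,t>0}$ such that $\H^c_\delta\fddto\H^c$ as $\delta\to0$. These fields have the following properties.
\begin{enumerate}[(i)]
\item $\H^1$ is the KPZ fixed point $\H$. The finite-dimensional distributions of $\H^c$ are continuous and stochastically decreasing in $c$.
\item For all $a>0$ and $\beta\in\R$, the fields
\[
a\H^c(a^{-2}x,a^{-3}t),\qquad \H^c(x+\beta t,t)+2\beta x+\beta^2t,\qquad \H^c(-x,t)
\]
have the same law as $\H^c$. In particular, $\H^c(x,1)+x^2$ is stationary.
\item The processes $\H^c(\cdot,1)$, $c>0$, can be realized as continuous curves on one probability space so that $\H^c(\cdot,1)\ge\H^{c'}(\cdot,1)$ almost surely whenever $c\le c'$, and $\{\H^k(\cdot,1)\}_{k\in\N}$ is the parabolic Airy line ensemble.
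\item We have $\proba(\H^c(0,1)>y)\le e^{-\frac43cy^{3/2}}$ for all $y\ge0$, and
\[
\lim_{y\to\infty}y^{-3/2}\log\proba\pp{\H^c(0,1)>y}=-\frac43c.
\]
In particular, different values of $c$ give different laws.
\end{enumerate}
\end{Thm}

We deduce this from a result in which the constant $c$ is replaced by a function. For $\nu\subset\mu$, let $\col(\mu/\nu)$ and $\row(\mu/\nu)$ be the numbers of columns and rows that meet $\mu/\nu$. For $u\in[0,1]$, define a matrix indexed by Young diagrams by
\[
B_u(\mu,\nu):=u^{\col(\mu/\nu)-1}(1-u)^{\row(\mu/\nu)-1}
\]
if $\nu\subset\mu$ and $\mu/\nu$ is nonempty and edge-connected, and $B_u(\mu,\nu):=0$ otherwise. For a bounded measurable function $n$ on $[0,1]$, put
\[
\bar n:=\int_0^1n(u)\d u,\qquad B_n:=\int_0^1n(u)B_u\d u,\qquad Z_n:=\exp(B_n),\qquad f_n(\mu):=Z_n(\mu,\emptyset).
\]
Each entry of $Z_n$ is a finite sum. If $n\ge0$ and $\bar n>0$, then $f_n>0$, and we let $\lambda^n$ be the process started from $\emptyset$ with rates $f_n(\mu+\square)/f_n(\mu)$. For $n=0$ we set $\lambda^n\equiv\emptyset$. We shall see that $f_n=\Omega(\cdot;c)$ when $n\equiv c$.

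By a {\em density} we mean a bounded measurable function $N:\R\to[0,\infty)$. Define $\H^N_\delta$ by \eqref{eq:scaling} with $\lambda^n$ in place of $\lambda^c$, where
\begin{equation}\label{eq:uv}
n(u)=N(v),\qquad u=\frac{1-\delta v}2.
\end{equation}
The variable $v$ labels the slope $2v$ of the height function.

Next we describe the martingales. Let $\B$ be a two-sided Brownian motion with variance $2|x|$, independent of $\H$, and let $x_\pm=\max\{\pm x,0\}$. For real $\xi,\eta$ set
\begin{equation}\label{eq:m}
\m_t(\xi,\eta):=e^{t(\eta^3-\xi^3)/3}\,\E_\B\exp\pp{(\xi-\eta)\max_{x\in\R}\ccbb{\H(x,t)+\B(x)-2\xi x_++2\eta x_-}},
\end{equation}
where the expectation is over $\B$ only. We shall prove that $\m_t$ almost surely extends to an entire function on $\C^2$. If $N-1$ has compact support, let $\Phi(w):=\exp\pp{\int_\R\frac{N(v)-1}{w-v}\d v}$, and define matrices $\mathsf X$ and $\mathsf S$ by the following expansions at zero and at infinity:
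\begin{equation}\label{eq:XS}
\frac{\m_t(\xi,\eta)-1}{\eta-\xi}=\sum_{p,q\ge0}\mathsf X_{pq}\xi^p\eta^q,\qquad
\frac{\Phi(z)/\Phi(w)-1}{w-z}=\sum_{p,q\ge0}\mathsf S_{qp}z^{-q-1}w^{-p-1}.
\end{equation}
Set $\M^N_t:=\det(I+\mathsf X\mathsf S)$. For example, $\M^N_t=\m_t(\xi,\eta)$ when $N=1-\ind_{[\eta,\xi]}$.

\begin{Thm}\label{thm:2}
Let $N$ be a density with $\liminf_{|v|\to\infty}N(v)>0$. Then $\H^N_\delta\fddto\H^N$ as $\delta\to0$, for a real-valued random field $\H^N$. For each $t$, the process $\H^N(\cdot,t)$ has a continuous version. Moreover, the following hold.
\begin{enumerate}[(i)]
\item If $N-1$ has compact support, then $\M^N_t$ is a nonnegative martingale of mean one for the KPZ fixed point. It is the density of the law of $\H^N$ with respect to the law of $\H$, both restricted to times in $(0,t]$. In particular, $\H^N$ is Markov in time.
\item In general, $\H^{N_K}\fddto\H^N$ as $K\to\infty$, where $N_K$ equals $N$ on $[-K,K]$ and one elsewhere.
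\item If $N'\ge N$ is another density, then $\H^N$ stochastically dominates $\H^{N'}$, and
\begin{equation}\label{eq:tail}
\proba\pp{\H^{N'}(x,t)>y}\le\proba\pp{\H^N(x,t)>y}\exp\pp{-\int_\R(N'-N)(v)\,(y-2vx-v^2t)_+\d v}.
\end{equation}
This also holds for $N=0$, with the probability on the right replaced by one.
\end{enumerate}
\end{Thm}

\begin{Rem}
These are conditional laws in the following sense. Given its profile at any time $T$, the process $\lambda^n$ on $[0,T]$ is TASEP conditioned to reach that profile. The same relation holds between $\H^N$ and $\H$ in Theorem \ref{thm:2}(i). For an integer $k$ the conditioning is explicit. Choose $k-1$ independent uniform diagrams in a large square, and condition on their being nested inside $\lambda_T$. As the square grows, the conditional law of TASEP on $[0,T]$ tends to the law of $\lambda^k$.
\end{Rem}

\begin{Rem}
The algebra behind $\lambda^n$ is largely known. The functions $f_n$ are specializations of the dual Grothendieck polynomials of Lam and Pylyavskyy \cite{LP}, and \eqref{eq:PZ} below is a form of the skew Cauchy identity of Yeliussizov \cite{Y}. Ferroni, Morales and Panova \cite{FMP} proved positivity of $\Omega$ by reducing it to the linear coefficients for connected skew shapes, which are the entries of $\int_0^1B_u\d u$.

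The closest earlier work is by Gorin and Korotkikh \cite{GK}. They used specializations of the same kind to construct Doob transforms of discrete-time TASEP, and they obtained limit theorems, with finite GUE limits, for those confined to finitely many rows and columns. What is new here is the limit on the KPZ scale. We do not know of an earlier construction of Airy lines with non-integer index. The Airy wanderer ensembles (see \cite{Dim}) are different deformations, and are not stationary.
\end{Rem}

\subsection{Comments and conjectures regarding the upper tail}
Nothing in this subsection is used in the proofs.

The exponential in \eqref{eq:tail} is a Poisson void probability. It is the probability that no plane $a+2vx+v^2t$ passes below height $y$ at $(x,t)$, when the pairs $(v,a)$ have intensity $(N'-N)(v)\d v\d a$ on $\R\times\R_+$. In this picture the Tracy--Widom exponent $\frac43y^{3/2}=\int(y-v^2)_+\d v$ is the expected number of planes that have to be missing.

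Now take $N=1-\ind_{[-\alpha,\alpha]}$. In the cone $|x|\le\alpha t$, the lower envelope of the remaining planes is close to the tent $\alpha^2t-2\alpha|x|$. This is the limit shape under the conditioning of \cite{LW}; see \cite{DT}. Heuristically, then, conditioning on one large height deletes an interval of slopes, whereas $\H^c$ with $c<1$ thins all slopes evenly. This suggests the following.

\begin{Conj}
Let $\Pi$ be a Poisson process of unit intensity on $\R\times\R_+$. As $c\to0$,
\[
c\,\H^c(x/c,t/c)\fddto\min_{(v,a)\in\Pi}\ccbb{a+2vx+v^2t}.
\]
\end{Conj}

For one-point marginals, \eqref{eq:tail} gives one of the two inequalities. Along each ridge of the limiting surface we expect a minimum of two Brownian motions, as in \cite{LW}.

By Theorem \ref{thm:2}, $\H^c$ is a limit of Markov processes. We have not shown that the Markov property survives this limit, and we have not studied regularity in time.

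\begin{Conj}
For every $c>0$, the field $\H^c$ is jointly continuous and Markov in time.
\end{Conj}

{\em Here is the plan.} Section \ref{sec:prelim} contains the algebraic identities and two couplings. Section \ref{sec:compact} treats the case where $N-1$ has compact support. Section \ref{sec:general} shows that large slopes have little effect, and completes the proofs of both theorems.

\section{Preliminaries}\label{sec:prelim}
Let $\sL$ and $P_T$ be the generator and the semigroup of TASEP, and write $\H_\delta:=\H^1_\delta$. When $t$ and $\delta$ are given, we put $T=2\delta^{-3}t$ and call $h(x)=\delta^{-2}t-\delta\mu(2\delta^{-2}x)$ the {\em profile} of $\mu$. Larger diagrams have lower profiles. A profile changes by $\delta$ between neighboring lattice points, so we round spatial points to the lattice without comment.

\subsection{A commuting family of matrices}
Let $\nu\subset\mu$. Each column corresponds to one up step of $\nu$ and one up step of $\mu$, and it meets $\mu/\nu$ exactly when these two steps differ. Hence $\col(\mu/\nu)$ is the number of up steps of either path that are not steps of the other. The same holds for rows and down steps.

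Set $A_u(\mu,\nu):=u^{\col(\mu/\nu)}\ind_{\{\nu\subset\mu\}}$. We quote two facts about the skew dual Grothendieck polynomials $g_{\mu/\nu}$. First, they are symmetric functions, and
\begin{equation}\label{eq:g}
g_{\mu/\nu}(u_1,\dots,u_m)=(A_{u_1}\cdots A_{u_m})(\mu,\nu);
\end{equation}
see \cite{LP}. In particular the matrices $A_u$ commute. Second, in plethystic notation,
\begin{equation}\label{eq:JT}
g_\mu[\rho]=\det\big[h_{\mu_i-i+j}[\rho+i-1]\big]_{i,j=1}^d,
\end{equation}
where $d$ is the number of rows of $\mu$ and the $h_r$ are the complete symmetric functions; see \cite[Theorem 1.3]{HJKSS}.

\begin{Lem}\label{lem:algebra}
We have $Z_nZ_{n'}=Z_{n+n'}$. For $a\in[0,1]$ and $\nu\subset\mu$,
\begin{equation}\label{eq:Z}
Z_{\ind_{[0,a]}}(\mu,\nu)=a^{\col(\mu/\nu)},\qquad Z_{\ind_{[a,1]}}(\mu,\nu)=(1-a)^{\row(\mu/\nu)}.
\end{equation}
Moreover,
\begin{equation}\label{eq:PZ}
P_TZ_n=e^{T\bar n}Z_nP_T.
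\end{equation}
\end{Lem}

In particular $Z_1(\mu,\nu)=\ind_{\{\nu\subset\mu\}}$. So $f_c(\mu)=\Omega(\mu;c)$ for $c\in\N$, and hence for all $c$, both sides being polynomials.

\begin{proof}
We first show that $\frac{\d}{\d u}A_u=B_uA_u$. In $\sum_\pi B_u(\mu,\pi)A_u(\pi,\nu)$, the path $\pi\ge\nu$ makes a single excursion below $\mu$. Suppose this excursion has $D$ down steps and $U$ up steps, and that $U'$ of the up steps are not steps of $\nu$. Then $\col(\pi/\nu)=\col(\mu/\nu)-U+U'$, so the term equals
\[
u^{\col(\mu/\nu)-1}\cdot(1-u)^{D-1}u^{U'}.
\]
Consider a walk that steps up with probability $u$, except when it has to step up to stay above $\nu$. The second factor is the probability that this walk traces the excursion after its first step. The walk surely returns to $\mu$, so these factors sum to one for each starting place. The possible starting places are the up steps of $\mu$ that are not steps of $\nu$, and there are $\col(\mu/\nu)$ of them. This proves the claim.

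It follows that the matrices $B_u=A_u^{-1}\frac{\d}{\d u}A_u$ commute, and so $Z_nZ_{n'}=Z_{n+n'}$. Since $A_0=I$, we get the first formula in \eqref{eq:Z}. Transposing diagrams exchanges $B_u$ and $B_{1-u}$, which gives the second.

Next we show that $\sL A_u=A_u(\sL+u)$. If $\nu\not\subset\mu$, the $(\mu,\nu)$ entries of both sides vanish unless $\nu\setminus\mu$ is one box, and then both equal $u^{\col(\mu/(\mu\cap\nu))}$. Let $\nu\subset\mu$. A diagram has one more addable box than it has removable boxes, so
\[
(\sL A_u-A_u\sL)(\mu,\nu)=A_u(\mu,\nu)\big(1+(u-1)(p-q)\big).
\]
Here $p$ counts the addable boxes of $\mu$, and $q$ the removable boxes of $\nu$, in the columns that do not meet $\mu/\nu$. Split these columns into maximal intervals. The first column of each interval contributes to $p$. The last column of each finite interval contributes to $q$. Each drop of column length inside an interval contributes once to both. Exactly one interval is infinite, so $p-q=1$, as required.

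Differentiating in $u$ gives $\sL B_u=B_u\sL+I$, and hence $\sL Z_n=Z_n(\sL+\bar n)$. So each column of $e^{T\bar n}Z_nP_T$ solves the backward equation. If $|n|\le k\in\N$, then $|Z_n(\mu,\nu)|\le Z_k(\mu,\nu)\le2^{k(\mu_1+\mu_1')}$, where $\mu_1$ and $\mu_1'$ are the lengths of the first row and column. These lengths grow as Poisson processes under TASEP. Dynkin's formula therefore applies, and gives \eqref{eq:PZ}.
\end{proof}

\subsection{Two couplings}\label{sec:couplings}
Let $n\ge0$. The column $\emptyset$ of \eqref{eq:PZ} reads $P_Tf_n=e^{T(\bar n-1)}f_n$. Thus $\lambda^n$ is a Doob transform of TASEP, and its density on $[0,T]$ is
\begin{equation}\label{eq:density}
e^{-T(\bar n-1)}f_n(\lambda_T).
\end{equation}

{\em Coupling at several times.} Let $n\le n'$ with $\bar n>0$, and let $P^n$ denote the semigroup of $\lambda^n$. The kernel $\Lambda(\mu,\nu):=Z_{n'-n}(\mu,\nu)f_n(\nu)/f_{n'}(\mu)$ is stochastic and is supported on $\nu\subset\mu$. By \eqref{eq:PZ}, $P^{n'}_s\Lambda=\Lambda P^n_s$. Following Diaconis and Fill \cite{DF}, move a pair $(\mu,\nu)$ to $(\tilde\mu,\tilde\nu)$ in a time step $s$ with probability
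\[
P^n_s(\nu,\tilde\nu)\,\frac{P^{n'}_s(\mu,\tilde\mu)\Lambda(\tilde\mu,\tilde\nu)}{(\Lambda P^n_s)(\mu,\tilde\nu)},
\]
starting from $(\emptyset,\emptyset)$. The second coordinate evolves by $P^n$. By induction, its conditional law given the history of the first coordinate is $\Lambda(\mu,\cdot)$, and the first coordinate evolves by $P^{n'}$. So we can arrange that $\lambda^n\subset\lambda^{n'}$ at any finite set of times.

{\em Coupling at one time.} Fix $T>0$ and let $G(\nu):=\proba(\nu\subset\lambda_T)$. The row $\emptyset$ of \eqref{eq:PZ} with $n=1$ gives $G(\nu)=e^TP_T(\emptyset,\nu)$. The same row with general $n$ then shows that
\[
Q_n(\nu,\mu):=e^{-T\bar n}Z_n(\mu,\nu)\frac{G(\mu)}{G(\nu)}
\]
is stochastic. We have $Q_nQ_{n'}=Q_{n+n'}$, and $Q_n(\emptyset,\cdot)$ is the law of $\lambda^n_T$. So $Q_{n'}$ turns $\lambda^n_T$ into a larger diagram with the law of $\lambda_T^{n+n'}$. We call this {\em adding} $n'$, and we use the same word for densities through \eqref{eq:uv}. We shall use two ways of carrying it out.

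First, $\{Q_{sn}\}_{s\ge0}$ is the semigroup of a jump process with rates $B_n(\mu,\nu)G(\mu)/G(\nu)$. Its total jump rate is $T\bar n$ for every $n$. Hence for almost every $u$,
\begin{equation}\label{eq:total}
\sum_\mu B_u(\mu,\nu)\frac{G(\mu)}{G(\nu)}=T.
\end{equation}

Second, for $\nu\subset\pi\subset\mu$, \eqref{eq:Z} gives
\begin{equation}\label{eq:reflect}
Q_{\ind_{[0,a]}}(\nu,\pi)\,Q_{\ind_{[a,1]}}(\pi,\mu)=Q_1(\nu,\mu)\cdot a^{\col(\pi/\nu)}(1-a)^{\row(\mu/\pi)}.
\end{equation}
Consider a walk from left to right that steps up with probability $a$, except when a step is forced by the requirement to stay between $\nu$ and $\mu$. The last factor in \eqref{eq:reflect} is the probability that it traces $\pi$. So to add $\ind_{[0,a]}$, we may sample $\mu$ from $Q_1(\nu,\cdot)$ and then run this reflected walk.

\subsection{Integer densities}\label{sec:integer}
By \cite{MQR}, $\H_\delta\fddto\H$. Adding the constant one repeatedly gives diagrams $\lambda_T^1\subset\dots\subset\lambda_T^k$ with joint law $e^{-kT}G(\lambda_T^k)$. Given the last of them, the others are uniform among nested sequences. Thus the paths $(j-\lambda^i_T(j))/2$ form a Bernoulli Gibbsian line ensemble in the sense of \cite{DFF}. By \cite[Corollary 1.3]{DFF}, such ensembles converge locally uniformly to the parabolic Airy line ensemble once their top curves converge to the parabolic Airy$_2$ process in finite-dimensional distributions. Therefore, in this coupling,
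\begin{equation}\label{eq:Airy}
\ccbb{\H^k_\delta(x,t)}_{k\in\N,x\in\R}\Rightarrow\ccbb{t^{1/3}\fA_k(t^{-2/3}x)}_{k\in\N,x\in\R}\quad\mbox{locally uniformly.}
\end{equation}

We record two standard facts. The number of points $\fA_i(0)$ above $-y$ is a sum of independent Bernoulli variables with mean of order $y^{3/2}$. Hence for fixed $k$ and $x$,
\begin{equation}\label{eq:lowertail}
\proba(\fA_k(x)\le-y)\le e^{-y}\quad\mbox{for all large $y$.}
\end{equation}
Also, $\max_x\H(x,t)$ is a multiple of a GOE Tracy--Widom variable \cite{J}. So it lies below any given level with positive probability.

\section{Proof for the case where $N-1$ has compact support}\label{sec:compact}
In this section we prove the convergence in Theorem \ref{thm:2}, together with part (i), when $N=1$ outside $[-R,R]$. Fix $t$, and let $\delta$ be small. For a diagram $\mu$ with profile $h$, set
\[
\M^N_\delta:=e^{-T(\bar n-1)}f_n(\mu),\qquad
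\m_\delta(\xi,\eta):=e^{-T(a-b)}(A_1A_aA_b^{-1})(\mu,\emptyset),
\]
where $a=(1-\delta\xi)/2$ and $b=(1-\delta\eta)/2$. The function $\m_\delta$ is entire and equals one on the diagonal. For $\xi,\eta\in(-1/\delta,1/\delta)$ it equals $\M^N_\delta$ with $N=1+\ind_{\{v>\xi\}}-\ind_{\{v>\eta\}}$. For $\kappa>0$ write
\[
h^*_\kappa:=\sup_{x\in\R}\{h(x)+\kappa|x|\}.
\]
The proof rests on three lemmas.

\begin{Lem}\label{lem:det}
We have $\M^N_\delta=\det(I+\mathsf X\mathsf S)$, with $\m_\delta$ in place of $\m_t$ in \eqref{eq:XS}. For the uniform norm on $\{|\xi|,|\eta|\le5R\}$, this determinant is continuous in $\m$ and bounded on bounded sets. It is also continuous under bounded weak convergence of functions $N-1$ supported in $[-R,R]$.
\end{Lem}

\begin{Lem}\label{lem:m}
For every $r$ there are $\kappa$ and $C$ such that, for all small $\delta$ and all $\mu$,
\[
\sup_{|\xi|,|\eta|\le r}|\m_\delta(\xi,\eta)|\le C\exp\pp{C|h(0)|+C|h^*_\kappa|}.
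\]
Suppose that profiles $h_\delta$ converge locally uniformly to $h$, and that $\limsup_{\delta\to0}(h_\delta)^*_\kappa<\infty$ for every $\kappa$. Then $\m_\delta$ converges locally uniformly on $\C^2$. On $\R^2$ the limit is given by \eqref{eq:m}, with $h$ in place of $\H(\cdot,t)$.
\end{Lem}

\begin{Lem}\label{lem:UI}
Let $\mu=\lambda_T$. Then $\limsup_{\delta\to0}\E e^{ph^*_\kappa}<\infty$ for all $p,\kappa>0$, and $\M^N_\delta$ is uniformly integrable as $\delta\to0$.
\end{Lem}

Assume the lemmas. Let $F$ be a bounded continuous function of finitely many heights at times in $(0,t]$. By \eqref{eq:density}, $\E F(\H^N_\delta)=\E[F(\H_\delta)\M^N_\delta]$. By \eqref{eq:Airy}, Lemma \ref{lem:UI} and Skorokhod's representation, we may assume along a subsequence that these heights converge almost surely, and that $\H_\delta(\cdot,t)$ satisfies the hypotheses of Lemma \ref{lem:m} with limit $\H(\cdot,t)$. Then $\m_t$ is entire, and $\M^N_\delta\to\M^N_t$ by Lemma \ref{lem:det}. Uniform integrability gives
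\[
\lim_{\delta\to0}\E F(\H^N_\delta)=\E\left[F(\H)\M^N_t\right],\qquad \E\M^N_t=1.
\]
This proves the convergence and identifies the density. Since $t$ is arbitrary, the densities form a martingale. Finally, $\M^N_t$ depends only on $t$ and $\H(\cdot,t)$, so $\H^N$ inherits the Markov property of $\H$.

\subsection{Proof of Lemma \ref{lem:det}}
Cauchy's estimates give $|\mathsf X_{pq}|\le C(4R)^{-p-q}$ and $|\mathsf S_{qp}|\le C'(2R)^{p+q}$. Here $C$ is controlled by the stated norm of $\m$, and $C'$ by $\sup|N-1|$. With $D={\rm diag}((3R)^p)$, both $D\mathsf XD$ and $D^{-1}\mathsf SD^{-1}$ have geometrically decaying entries. So the determinant is well defined and has the stated properties.

The quantity $\M^N_\delta$ makes sense for signed $N$, and it is also weakly continuous. Every bounded function on $[-R,R]$ is a bounded weak limit of integer-valued step functions. We may therefore assume that
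\[
N-1=\sum_{i=1}^m\pp{\ind_{\{v>\xi_i\}}-\ind_{\{v>\eta_i\}}},\qquad\mbox{so that}\qquad\Phi(w)=\prod_{i=1}^m\frac{w-\xi_i}{w-\eta_i},
\]
with distinct $\xi_i,\eta_j\in[-R,R]$. We claim that
\begin{equation}\label{eq:Fay}
\M^N_\delta=\det\left[\frac{\m_\delta(\xi_i,\eta_j)}{\eta_j-\xi_i}\right]_{i,j=1}^m\Big/\det\left[\frac1{\eta_j-\xi_i}\right]_{i,j=1}^m.
\end{equation}
This is an instance of Fay's identity for tau functions of the KP hierarchy. We include the short proof.

Let $a_i,b_i$ correspond to $\xi_i,\eta_i$, and put $\Psi(w)=\prod_i(w-b_i)/(w-a_i)$. For a rational function $\psi$, put $\phi_i(\psi)=\oint w^{\mu_i}(w-1)^{-i}\psi(w)\frac{\d w}{2\pi{\rm i}}$, the integral being over a large circle. By \eqref{eq:g} and \eqref{eq:JT},
\[
f_n(\mu)=g_\mu\Big[1+\sum_ia_i-\sum_ib_i\Big]=\det\left[\phi_i(w^{j-1}\Psi)\right]_{i,j=1}^d.
\]
Apply the $d+m$ functionals $\phi_i$ and $\psi\mapsto\psi(b_j)$ to the $d+m$ functions $1,w,\dots,w^{d-1}$ and $1/(w-a_i)$. We compute the resulting determinant in two ways.

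Replacing each $w^{j-1}$ by $w^{j-1}\Psi$ is a unitriangular change of basis, and $\Psi$ vanishes at every $b_j$. So the determinant is $f_n(\mu)\det[1/(b_j-a_i)]$. On the other hand, the block $[\phi_i(w^{j-1})]$ has determinant $g_\mu[1]=1$, and each entry of its Schur complement depends on only one pair $(a_i,b_j)$. The case $m=1$ identifies that entry as $g_\mu[1+a_i-b_j]/(b_j-a_i)$. Equating the two results, and multiplying rows and columns by the exponential factors, gives \eqref{eq:Fay}.

Let $\mathsf C$ be the Cauchy matrix in the denominator of \eqref{eq:Fay}. The matrix in the numerator has entries $\mathsf C_{ij}+\sum_{p,q}\xi_i^p\mathsf X_{pq}\eta_j^q$. Hence $\M^N_\delta=\det(I+\mathsf X\mathsf S')$ with $\mathsf S'_{qp}=\sum_{i,j}\eta_j^q(\mathsf C^{-1})_{ji}\xi_i^p$. Now border $\mathsf C$ by taking $\xi_{m+1}=z$ and $\eta_{m+1}=w$. Cauchy's determinant formula gives
\[
\frac1{w-z}+\sum_{i,j}\frac{(\mathsf C^{-1})_{ji}}{(z-\eta_j)(w-\xi_i)}=\frac1{w-z}\,\frac{\Phi(z)}{\Phi(w)}.
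\]
Expanding at infinity shows that $\mathsf S'=\mathsf S$.

\subsection{Proof of Lemma \ref{lem:m}}
We first write $\m_\delta$ as a random walk expectation. This is in the spirit of the Brownian scattering transform of \cite{MQR}.

Let $a,b\in(0,1)$. Put $\varphi(\emptyset)=1$, and $\varphi(\nu)=(a-b)a^{\nu_1-1}(1-b)^{\nu_1'-1}$ for $\nu\ne\emptyset$. For $1\le i\le\mu_1$,
\[
\sum_{\nu\subset\mu:\,\nu_1=i}b^{\col(\mu/\nu)}(1-b)^{\nu_1'-1}=b^{\mu_1-i}.
\]
Indeed, the columns after the $i$-th contribute $b^{\mu_1-i}$. Once these columns and the first row are deleted, the remaining sum is an entry of $Z_{\ind_{[0,b]}}Z_{\ind_{[b,1]}}=Z_1$, and equals one. Summing over $i$ gives $(A_b\varphi)(\mu)=a^{\mu_1}=A_a(\mu,\emptyset)$. Therefore $(A_1A_aA_b^{-1})(\mu,\emptyset)=\sum_{\nu\subset\mu}\varphi(\nu)$.

Let $W$ be a two-sided walk with $W(0)=0$. Its steps, read from left to right, are up with probability $b$ to the left of zero and $a$ to the right. Put $q=\frac{a(1-b)}{b(1-a)}$. If $\nu(0)=2i>0$, the probability that $2i+W$ traces $\nu$ on $[-\nu_1',\nu_1]$ is $q^{-i}a^{\nu_1}(1-b)^{\nu_1'}$. Since $1-q^{-1}=\frac{a-b}{a(1-b)}$, we get
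\[
\sum_{\nu\subset\mu}\varphi(\nu)=1+\sum_{i\ge1}(q^i-q^{i-1})\,\proba(2i+W\le\mu)=\E\, q^{\frac12\min_j(\mu(j)-W(j))}.
\]
Let $w(x)=\delta W(2\delta^{-2}x)$, which has mean $-2\xi x_++2\eta x_-$. The last identity becomes
\begin{equation}\label{eq:mY}
\m_\delta(\xi,\eta)=\gamma\,\E e^{-\theta Y},\qquad Y:=\max_x\{h(x)+w(x)\},
\end{equation}
where, locally uniformly on $\C^2$ as $\delta\to0$,
\[
\theta:=\frac{{\rm artanh}(\delta\eta)-{\rm artanh}(\delta\xi)}\delta\to\eta-\xi,\qquad
\gamma:=e^{\delta^{-2}t(\theta-\eta+\xi)}\to e^{t(\eta^3-\xi^3)/3}.
\]

To pass to complex parameters, let $Y_j$ be the maximum in \eqref{eq:mY} over $|x|\le j$. Let $\E_0$ refer to the symmetric walk. Let $\Gamma_j$ be the likelihood ratio of the steps in $|x|\le j$. A step $s=\pm1$ contributes to $\Gamma_j$ the factor $1-\delta\xi s$ if it is on the right, and $1-\delta\eta s$ if it is on the left. Then
\begin{equation}\label{eq:series}
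\gamma^{-1}\m_\delta(\xi,\eta)=e^{-\theta h(0)}+\sum_{j\ge1}\E_0\left[\Gamma_j\pp{e^{-\theta Y_j}-e^{-\theta Y_{j-1}}}\right].
\end{equation}
The sum is finite, because $\mu-W$ attains its minimum in $[-\mu_1',\mu_1]$. By analyticity, \eqref{eq:series} holds for all complex $\xi,\eta$ of modulus less than $1/\delta$.

Let $|\xi|,|\eta|\le r$, so that $|\theta|\le3r$ for small $\delta$. Put $\bar w_j=\max_{|x|\le j}w(x)$. We have $h(0)\le Y_j\le h^*_\kappa+\bar w_j$. If $Y_j\ne Y_{j-1}$, then $\bar w_j+h^*_\kappa-h(0)-\kappa(j-1)\ge0$. Consequently
\[
\left|e^{-\theta Y_j}-e^{-\theta Y_{j-1}}\right|\le2\exp\big((3r+1)(|h(0)|+|h^*_\kappa|+\bar w_j)-\kappa(j-1)\big).
\]
Each fixed moment of $|\Gamma_j|$ and of $e^{\bar w_j}$ is at most $Ce^{Cj}$, with $C$ independent of $\delta$ and $\kappa$. For $\Gamma_j$ this follows from independence of the steps, and for $\bar w_j$ from Doob's inequality. By the Cauchy--Schwarz inequality, the terms of \eqref{eq:series} decay geometrically once $\kappa$ is large, uniformly in $\delta$. This proves the bound.

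For the convergence, Donsker's theorem applies to each term of \eqref{eq:series}. The limit of $\Gamma_j$ is $\exp(-\xi\B(j)+\eta\B(-j)-(\xi^2+\eta^2)j)$. So $\m_\delta$ converges pointwise, and then locally uniformly by Vitali's theorem. For real $\xi,\eta$, the limiting series telescopes to \eqref{eq:m} by the Cameron--Martin formula and monotone convergence.

\subsection{Proof of Lemma \ref{lem:UI}}
By \eqref{eq:density}, $\E\m_\delta(\xi,\eta)=1$ for real parameters. Take $\xi=-\kappa/2$ and $\eta=\xi-p$, so that $\theta\le-p$. Jensen's inequality in \eqref{eq:mY} gives
\[
\m_\delta(\xi,\eta)\ge\gamma\exp\Big(|\theta|\sup_{x\ge0}\{h(x)+\kappa x\}\Big).
\]
Taking expectations, and using reflection symmetry, proves the first claim.

Let $N_0=1-\ind_{[-R,R]}$, so that $\M_\delta^{N_0}=\m_\delta(R,-R)$. For these parameters the walk $w$ drifts downward on both sides of zero. An exponential supermartingale gives $\proba(\sup_x\{w(x)-4R|x|\}>y)\le2e^{-4Ry}$. Hence $\M^{N_0}_\delta\le C(1+e^{3Rh^*_{4R}})$, which is bounded in $L^2$. It follows that for each $\kappa$, the variable $h^*_\kappa$ is also tight from above when $h=\H^{N_0}_\delta(\cdot,t)$.

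Choose $k\in\N$ with $N_0\le N\le k$. By Lemmas \ref{lem:det} and \ref{lem:m}, there is $\kappa$ such that $\M^N_\delta$ is bounded by a constant $C_y$ on the event $\{h^*_\kappa\le y,\ h(0)\ge-y\}$. By the monotone coupling,
\[
\E\left[\M^N_\delta;\,\M^N_\delta>C_y\right]\le\proba\pp{(\H^{N_0}_\delta(\cdot,t))^*_\kappa>y}+\proba\pp{\H^k_\delta(0,t)<-y}.
\]
The right-hand side tends to zero as $\delta\to0$ and then $y\to\infty$, by the previous paragraph and \eqref{eq:Airy}. This proves uniform integrability.

\section{Proof for general densities}\label{sec:general}
Choose $c_0\in(0,1]$, $K_0>0$ and $k\in\N$ such that $N\le k$ everywhere and $N(v)\ge c_0$ for $|v|\ge K_0$. For $K>K_0$, let $N_{K,b}$ be the density that equals $N$ on $[-K,K]$ and the constant $b$ elsewhere.

We need two lemmas. The second is the main estimate. It says that adding slopes beyond $\pm2K$ replaces a profile by its Lipschitz minorant, whatever their density is.

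\begin{Lem}\label{lem:tail}
For all densities $N\le N'$ and all lattice points $x$, inequality \eqref{eq:tail} holds for $\H^N_\delta$ and $\H^{N'}_\delta$, with the integral taken over $|v|<1/\delta$.
\end{Lem}

\begin{Lem}\label{lem:local}
Fix $t,r,M>0$. Let $J=[-r-1,r+1]$, $\epsilon=K^{-1/4}$ and $\ell=2K(1-\epsilon)$. Let $N_{K,c_0}\le N'\le N_{K,k}$. Put $h^0=\H_\delta^{N_{K,0}}(\cdot,t)$, let $h$ be obtained from $h^0$ by adding $N'-N_{K,0}$, and set
\[
e(x):=\min_{z\in J}\ccbb{h^0(z)+\ell|x-z|}.
\]
If $K$ is large enough, depending only on $t,r,M,c_0,K_0$ and $k$, then for all $|x|\le r$,
\[
\limsup_{\delta\to0}\proba\Big(|h(x)-e(x)|>5K^{-1/8},\ \min_Jh^0\ge-M\Big)\le e^{-K^{1/8}}.
\]
\end{Lem}

\begin{proof}[Proof of Theorem \ref{thm:2}]
The profile $h^0$ stochastically dominates $\H^k_\delta(\cdot,t)$. So by \eqref{eq:Airy}, $\limsup_{\delta\to0}\proba(\min_Jh^0<-M)$ tends to zero as $M\to\infty$, uniformly in $K$. The function $e$ does not depend on $N'$. Lemma \ref{lem:local} therefore gives, for each $(x,t)$,
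\begin{equation}\label{eq:squeeze}
\lim_{K\to\infty}\limsup_{\delta\to0}\pp{\E\arctan\H_\delta^{N_{K,c_0}}(x,t)-\E\arctan\H_\delta^{N_{K,k}}(x,t)}=0.
\end{equation}
This is uniform over all $N$ with the same $c_0,K_0,k$.

Fix finitely many space-time points, and let $N_{K,c_0}\le N'\le N_{K,k}$. In the coupling at several times, $\arctan\H_\delta^{N_{K,c_0}}-\arctan\H_\delta^{N'}$ is nonnegative at these points. Its mean is at most the difference in \eqref{eq:squeeze}. So as $\delta\to0$ and then $K\to\infty$, the joint laws for all such $N'$ become close to one another, as laws on a power of $[-\infty,\infty]$.

We apply this to $N'=N$ and to $N'=N_{K,1}=N_K$. The fields $\H_\delta^{N_K}$ converge as $\delta\to0$ by Section \ref{sec:compact}. Hence $\H^N_\delta$ converges, and its limit is $\lim_{K\to\infty}\H^{N_K}$. The limit is finite, since \eqref{eq:Airy} bounds it from below, and Lemma \ref{lem:tail}, started from the zero density, bounds it from above. This proves the convergence and part (ii). Part (iii) follows from the same coupling and Lemma \ref{lem:tail}. Here we first take $y$ to be a continuity point, and then use right continuity.

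It remains to prove continuity in $x$. Add $k-N$ to $\H^N_\delta(\cdot,t)$, and let $V$ be a joint subsequential limit of the minimum over $J$ of the resulting profile. Then $V$ is finite by \eqref{eq:Airy}. For any $K$ we may build $\H^N_\delta(\cdot,t)$ from $h^0$, and then $\min_Jh^0$ is at least this minimum. Let $x,x'\in[-r,r]$ with $|x-x'|\le2^{-j}$, and take $K=2^{j/2}$. Since $e$ is $\ell$-Lipschitz, Lemma \ref{lem:local} gives for large $j$
\[
\proba\pp{|\H^N(x,t)-\H^N(x',t)|>12\cdot2^{-j/16},\ V>-M}\le2\exp\pp{-2^{j/16}}.
\]
The Borel--Cantelli lemma and dyadic chaining give a continuous version on $[-r,r]$, on the event $\{V>-M\}$. Now let $M$ and $r$ tend to infinity.
\end{proof}

\subsection{Proof of Lemma \ref{lem:tail}}
We bound the rates of the jump process of Section \ref{sec:couplings} from below. Fix a diagram $\nu$, a site $j_0$, and an integer $i>\nu(j_0)$ of the same parity as $j_0$. Let $W$ be a two-sided walk with $W(j_0)=0$ that steps up with probability $u\in(0,1)$. Let $[j_1,j_2]\ni j_0$ be the interval of the excursion of $i+W$ above $\nu$. It is almost surely finite. Replace $\nu$ by $i+W$ on this interval.

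This produces each $\mu$ with $\mu(j_0)=i$ with probability $u(1-u)B_u(\mu,\nu)$. The event $\{\mu\subset\lambda_T\}$ is the intersection of $\{\nu\subset\lambda_T\}$ and $\{\mu\le\lambda_T\mbox{ on }[j_1,j_2]\}$. In the last passage representation of TASEP, both of these events are decreasing in the independent exponential weights. Harris' inequality thus gives
\begin{equation}\label{eq:rate}
\sum_{\mu:\,\mu(j_0)=i}B_u(\mu,\nu)\frac{G(\mu)}{G(\nu)}\ge\frac{\proba\pp{i+W\le\lambda_T\mbox{ on }[j_1,j_2]}}{u(1-u)}\ge\frac{\proba\pp{i\le\min(\lambda_T-W)}}{u(1-u)},
\end{equation}
where $\lambda_T$ is a sample of TASEP independent of $W$.

For $\nu=\emptyset$ and $j_0=0$, both inequalities are equalities. Summing over $i$ and using \eqref{eq:total}, we find $\E\min(\lambda_T-W)=2Tu(1-u)$ for almost every $u$. Moving the zero of $W$ to a general site $j_0$ gives
\[
\E\min(\lambda_T-W)=2Tu(1-u)+(2u-1)j_0=\delta^{-3}t-\delta^{-1}(2vx+v^2t),
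\]
where $j_0=2\delta^{-2}x$ and $u=(1-\delta v)/2$.

Suppose that the profile of $\nu$ exceeds $y$ at $x$. Sum \eqref{eq:rate} over all $i\ge\delta^{-3}t-\delta^{-1}y$ of the right parity. By Jensen's inequality and $u(1-u)\le1/4$, the sum is at least $2\delta^{-1}(y-2vx-v^2t)_+$. Since $|\d u|=\delta\,\d v/2$, the process that adds $N'-N$ jumps to a profile at most $y$ at $x$ with rate at least
\[
\int_{|v|<1/\delta}(N'-N)(v)\,(y-2vx-v^2t)_+\d v.
\]
This bound does not depend on $\nu$. The process runs for one unit of time and its profile only decreases. The lemma follows.

\subsection{Proof of Lemma \ref{lem:local}}
Given $h^0$, the profile $h$ is stochastically decreasing in $N'$. So it suffices to bound $h(x)$ from below for $N'=N_{K,k}$, and from above for $N'=N_{K,c_0}$. Call an event {\em negligible} if the $\limsup$ of its probability as $\delta\to0$ is $o(e^{-K^{1/8}})$. By Lemma \ref{lem:tail}, $\proba(h^0(x)>K^{1/8})\le\exp(-K^{3/16}/C)$ for large $K$ and small $\delta$. We may therefore assume that
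\[
e(x)\le h^0(x)\le K^{1/8}\qquad\mbox{and}\qquad\min_Jh^0\ge-M.
\]

{\em Lower bound.} Consider the tent $\tau(z):=e(x)-\ell|z-x|$. We have $h^0\ge\tau$ on $J$, and $\tau\le-K$ at both ends of $J$. We reach $N_{K,k}$ in $2k$ steps, each of which adds $\ind_{\{v>K\}}$ or $\ind_{\{v<-K\}}$. We claim that, outside a negligible event, a profile that is at least $\tau-i\epsilon$ on $J$ before a step is at least $\tau-(i+1)\epsilon$ on $J$ after it. By symmetry it is enough to consider $\ind_{\{v>K\}}$.

By \eqref{eq:reflect}, the new profile $g$ is a walk reflected between the old profile, which is its ceiling, and a floor. Let $w$ be the rescaled free walk that drives it. The drift of $w$ is $2K$. The floor stochastically dominates $\H^{k+1}_\delta(\cdot,t)$. By \eqref{eq:Airy} and \eqref{eq:lowertail}, it is at least $-K$ at the left end of $J$, outside a negligible event. Also, $w(z)-\ell z$ converges to a Brownian motion with drift $2K\epsilon$, and $K\epsilon^2=K^{1/2}$. So outside a negligible event,
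\[
w(z')-w(z)\ge\ell(z'-z)-\epsilon\qquad\mbox{for all $z\le z'$ in $J$.}
\]

Given $z'\in J$, let $z\le z'$ be the last point of $J$ at which $g$ touches its ceiling. If there is none, let $z$ be the left end of $J$. In both cases $g(z)\ge\tau(z)-i\epsilon$. A step that is forced downward ends on the ceiling, so there is no such step between $z$ and $z'$. Hence
\[
g(z')\ge g(z)+w(z')-w(z)\ge\tau(z)+\ell(z'-z)-(i+1)\epsilon\ge\tau(z')-(i+1)\epsilon.
\]
This proves the claim. After $2k$ steps we obtain $h(x)\ge e(x)-2k\epsilon\ge e(x)-5K^{-1/8}$.

{\em Upper bound.} Condition on $h^0$, and let $z$ be a minimizer in the definition of $e(x)$. By symmetry assume that $z\le x$. Then
\[
\ell(x-z)=e(x)-h^0(z)\le K^{1/8}+M.
\]
Put $y=e(x)+4K^{-1/8}$. We add $c_0\ind_{\{|v|>K\}}$ by the jump process. Suppose that the current profile exceeds $y+\epsilon$ at $x$. We use the first inequality in \eqref{eq:rate}, keeping only $v\in[K,K(1+\epsilon)]$ and only those walks $i+W$ whose profile $w$ satisfies $w(x)\in[y,y+\epsilon]$.

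Such a walk has drift $2v$. Since $x-z\le K^{-7/8}$, which is much smaller than $\epsilon^2$, the following holds with probability at least $1/2$:
\[
w(z')\ge w(x)-2v(x-z')_+-\epsilon\qquad\mbox{for all }z'\ge z.
\]
For large $K$ we have $(2v-\ell)(x-z)+\epsilon\le3\epsilon(K^{1/8}+M)+\epsilon\le4K^{-1/8}$. So on this event, $w\ge h^0(z)\ge-M$ on $[z,\infty)$. The current profile is at most $h^0(z)$ at $z$. Hence the excursion in \eqref{eq:rate} takes place in $[z,\infty)$, where $w\ge-M$. The event $\{i+W\le\lambda_T\mbox{ on }[j_1,j_2]\}$ then occurs whenever $\max_{x'}\H_\delta(x',t)\le-M$.

By \eqref{eq:Airy} and Lemma \ref{lem:UI}, this maximum converges in law to $\max_{x'}\H(x',t)$. So for small $\delta$ it is at most $-M$ with probability at least some $p=p(M,t)>0$. There are about $\epsilon/(2\delta)$ admissible values of $i$. The chosen values of $v$ have mass $c_0\delta K\epsilon/2$ in the variable $u$. So the profile at $x$ drops to $y+\epsilon$ or below with rate at least
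\[
(1-o(1))\cdot\frac\epsilon{2\delta}\cdot\frac{c_0\delta K\epsilon}2\cdot4\cdot\frac p2\ge\frac{c_0p}3K^{1/2}.
\]
Therefore $h(x)\le y+\epsilon\le e(x)+5K^{-1/8}$, except with probability $\exp(-c_0pK^{1/2}/3)$. This is negligible, and the proof is complete.

\subsection{Proof of Theorem \ref{thm:1}}
The convergence and the stochastic monotonicity are the case $N\equiv c$ of Theorem \ref{thm:2}, and $\H^1=\H$ by \cite{MQR}. Let $N_K$ equal $c$ on $[-K,K]$ and one elsewhere.

(i) By Lemma \ref{lem:det} and Scheff\'e's lemma, $\M_t^{N_K}$ is continuous in $c$ in $L^1$. By \eqref{eq:squeeze}, the convergence $\H^{N_K}\fddto\H^c$ is uniform for $c$ in compact subsets of $(0,\infty)$. So the law of $\H^c$ is continuous in $c$.

(ii) Scaling invariance follows from the identity $a\H^c_\delta(a^{-2}x,a^{-3}t)=\H^c_{a\delta}(x,t)$. Reflection invariance follows by transposing diagrams.

For the shear, let $\tilde\H(x,t)=\H(x+\beta t,t)+2\beta x+\beta^2t$. This field has the law of $\H$ \cite[Lemma 10.2]{DOV}. In \eqref{eq:m}, suppose that the zero of $\B$ and the corner of the drift are both moved from $0$ to $x_0$. By the Cameron--Martin formula on the interval between these points, the expectation is multiplied by $e^{-x_0(\eta^2-\xi^2)}$. Using this with $x_0=\beta t$ and with parameters $\xi-\beta$ and $\eta-\beta$, we find
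\[
\m_t[\tilde\H](\xi,\eta)=\m_t[\H](\xi-\beta,\eta-\beta).
\]
For integer-valued step functions, $\M^N_t$ is given by \eqref{eq:Fay} with $\m_t$ in place of $\m_\delta$. So $\M_t^N[\tilde\H]=\M_t^{N(\cdot+\beta)}[\H]$ for these, and by continuity whenever $N-1$ has compact support. Thus the shear of $\H^{N_K(\cdot+\beta)}$ has the law of $\H^{N_K}$. Both densities equal $c$ on $|v|\le K-|\beta|$. By the argument following \eqref{eq:squeeze}, both fields converge to $\H^c$ as $K\to\infty$. Hence $\H^c$ is shear invariant.

(iii) The jump process with semigroup $\{Q_c\}_{c\ge0}$ couples all the profiles $\H^c_\delta(\cdot,1)$ monotonically. Their joint finite-dimensional distributions are tight, so they all converge along some subnet. In the limit the curves are ordered, and each has a continuous version by Theorem \ref{thm:2}. By \eqref{eq:Airy}, those with integer index form the parabolic Airy line ensemble.

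(iv) The upper bound is \eqref{eq:tail} with $N=0$ and $N'=c$. For the lower bound, take an integer $k\ge c$. Then \eqref{eq:tail} gives
\[
\proba(\H^c(0,1)>y)\ge\proba(\fA_k(0)>y)\,e^{\frac43(k-c)y^{3/2}}.
\]
Let $\mathsf K$ be the Airy kernel. The number of Airy points above $y$ is a sum of independent Bernoulli variables, whose means are the eigenvalues of $\mathsf K$ on $(y,\infty)$. Considering the event that this number equals $k$, we get
\[
\proba(\fA_k(0)>y)\ge\frac{F_{\rm GUE}(y)}{k!}\int_{(y,\infty)^k}\det[\mathsf K(y_i,y_j)]_{i,j=1}^k\,\d y_1\cdots\d y_k.
\]
Fix $\epsilon>0$, and restrict each $y_i$ to the unit interval starting at $(1+i\epsilon)y$. As $y\to\infty$, $\mathsf K(y_i,y_j)\sim{\rm Ai}(y_i){\rm Ai}(y_j)/(\sqrt{y_i}+\sqrt{y_j})$. The Cauchy matrix $[(\sqrt{1+i\epsilon}+\sqrt{1+j\epsilon})^{-1}]$ has positive determinant. Hence
\[
\proba(\fA_k(0)>y)\ge\exp\pp{-\frac43k(1+k\epsilon)^{3/2}y^{3/2}(1+o(1))}.
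\]
Letting $y\to\infty$ and then $\epsilon\to0$ completes the proof.

\end{document}
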